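\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\numberwithin{equation}{section}
\newcommand{\head}[1]{\par\medskip\noindent\textit{#1}\ }
\newcommand{\sub}[1]{\par\medskip\refstepcounter{equation}\noindent(\theequation)\ \textit{#1}\ }
\setlist[enumerate]{label=(\roman*),itemsep=0ex}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
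\newcommand{\cO}{\mathcal{O}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\Nm}{\mathrm{N}}

\begin{document}
\title{\textbf{Counting commutes with reduction:\\ Manin's conjecture for linear GIT quotients}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let a connected reductive group over a number field act linearly on a vector space, freely on the semistable locus, with projective quotient and with no unstable divisor. We prove Manin's conjecture for the quotient, with Peyre's constant and with equidistribution, away from an explicit thin set. This covers every del Pezzo surface of degree five over every number field, moduli of point configurations, and amply stable quiver moduli. The proof counts points upstairs, averaged over all arithmetic principal bundles. The average is controlled by an index on coweights, modelled on the monotone index in the quantum GIT theorem of Pomerleano and Teleman.
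\end{abstract}

\section*{Main Results}

\head{The count.}
Let $G$ be a connected reductive group over a number field $F$, and $V$ a representation. Suppose that a GIT quotient $X=V/\!/G$ is projective, that $G$ acts freely on the semistable locus, and that the unstable locus has codimension at least two. Theorem~\ref{main} counts the rational points of $X$ of bounded anticanonical height, outside a thin set $Z$:
\begin{equation}\label{manin}
\#\{x\in X(F)\setminus Z \;:\; H(x)\le B\}\ \sim\ c\,B(\log B)^{r-1}.
\end{equation}
Here $r$ is the Picard rank of $X$, and $c$ is the constant predicted by Peyre. This is the conjecture of Manin and Peyre \cite{fmt,pe1} in its thin set form \cite{pe2,lst}. The group need not be split, and $X$ may have a finite automorphism group.

\head{Del Pezzo surfaces.}
Every smooth del Pezzo surface of degree five is such a quotient, and for $Z$ one can take the ten lines (Theorem~\ref{dp}). Del Pezzo surfaces of higher degree with a rational point are toric. The conjecture therefore holds for all del Pezzo surfaces of degree at least five, over all number fields.

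\head{The gauged count.}
Our plan comes from symplectic topology. Pomerleano and Teleman \cite{pt} describe the quantum cohomology of a monotone symplectic quotient by a theory upstairs, made equivariant for the loop group of $G$. Their tool is the \emph{monotone index}, which compares degree with action and in which the weights of the group action compete with the sum $2\rho$ of the positive roots. As a parameter grows, the index pushes the whole theory into a region that fibers over the quotient, with the loop group as fiber. Whatever stays behind is said to be \emph{trapped}.

We replace the loop group by the adelic group $G(\bA)$. The action becomes the logarithm of the height, and the degree becomes the logarithm of a weighted number of lattice points. Their difference is a piecewise linear function $\delta$ of a dominant coweight. We show that $\delta$ confines the count, in each degree, to a bounded neighborhood of a single coweight. There the lattice points equidistribute, and the fiber $G(\bA)$ can be divided out. No theorem of \cite{pt} is used, and no Floer theory.

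\head{Prior work.}
Two families of our quotients are classical: flag varieties of type $A$ \cite{fmt}, and toric varieties, treated by Batyrev and Tschinkel \cite{bt1} and, through universal torsors, by Salberger \cite{sal}. Harmonic analysis has settled the conjecture for many other equivariant compactifications \cite{clt,stt}, but it needs a large group acting on $X$.

Quintic del Pezzo surfaces have been treated case by case. De la Bret\`eche proved \eqref{manin} for the split surface over $\bQ$ \cite{dlb1} (see also \cite{br}), and with Fouvry for one non-split surface \cite{dlbf}. Bernert and Derenthal \cite{bd} handled the split surface over number fields, and Heath-Brown and Loughran \cite{hbl} handled general surfaces over $\bQ$ with a conic bundle. In higher dimension, the Segre cubic over $\bQ$ \cite{dlb2} and $\mathrm{Hilb}^2\bP^2$ \cite{lr} are known instances of \eqref{manin}. We know of no earlier general theorem for quotients by non-abelian groups.

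\head{Trapped points.}
Removing a closed subvariety is not always enough in Manin's conjecture \cite{bt2}, nor is it enough for our varieties \cite{lr}. The index identifies what has to go. A very unstable bundle forces its sections into the non-negative weight space $W$ of a coweight. Consider the map $G\times_PW\to V$, with $P$ the associated parabolic. If it is not onto, those sections lie in a proper subvariety. If the index vanishes and the map has degree at least two, they lift to a cover. In both cases they form a thin set.

\head{Cusps that contribute.}
One might expect the main term to come only from bundles that are nearly semistable. This fails already for the split quintic surface, where five of the six chambers that make up Peyre's constant lie in the cusp. The geometric core of the paper is Proposition~\ref{unique}: over each degree in the dual of the effective cone, there is exactly one coweight of index zero for which $G\times_PW\to V$ is birational.

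\head{Other sources.}
Averaging lattice point counts over a fundamental domain goes back to Siegel, Weil \cite{we} and Ono \cite{ono2}, and is central to Bhargava's work \cite{bh}. Weights are compared with roots, much as here, in convergence proofs for prehomogeneous zeta integrals \cite{fl}. The inequality $\delta\ge0$ and its case of equality are the linear version of Belkale and Kumar's Levi-movability \cite{bk}. Our use of birationality follows Ressayre's well-covering pairs \cite{re}, and the norm minimization is Kempf's \cite{ke}. The sieve is Ekedahl's \cite{ek}. Fixing all heights at once, as in Theorem~\ref{gauged}, was proposed by Peyre \cite{pe3}.

\head{Limitations.}
We obtain no error term, whereas several of the papers above do. We treat only anticanonical heights, and we use the codimension hypothesis throughout.

\section{Background and Statements}\label{back}

Let $F$ have degree $n$ over $\bQ$, ring of integers $\cO$ and adele ring $\bA$. We write $|\cdot|$ for the idele norm. A subset of the rational points of a variety is \emph{thin} if it is covered by a proper closed subvariety together with the images of the rational points of finitely many integral varieties, under generically finite dominant maps of degree at least two.

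\sub{Peyre's constant.}
Let $X$ be smooth and projective, with $\Pic X_{\bar F}$ a lattice and $-K_X$ big. Put $\fra=\Hom(\Pic X,\bR)$ and $r=\dim\fra$, and normalize the measure $db$ on $\fra$ by the lattice dual to $\Pic X$. Let $\Lambda\subset\fra$ be the cone dual to the effective cone, and $\kappa$ the linear form $-K_X$ on $\fra$. Define
\[
\alpha(X)=\frac1{(r-1)!}\int_\Lambda e^{-\kappa(b)}\,db,\qquad \beta(X)=\#H^1(F,\Pic X_{\bar F}).
\]
An adelic metric on $K_X$ gives an anticanonical height $H$ on $X(F)$ and measures $\omega_v$ on the $X(F_v)$. The Tamagawa measure on $X(\bA)$ is \cite{pe1}
\[
\omega_H=|\mathrm{disc}\,F|^{-\dim X/2}\cdot\lim_{s\to1}(s-1)^r\mathcal L(s)\cdot\prod\nolimits_v\mathcal L_v(1)^{-1}\omega_v ,
\]
where $\mathcal L$ is the Artin $L$-function of $\Pic X_{\bar F}$, with $\mathcal L_v=1$ at infinite places. The constant predicted in \eqref{manin} is $c=\alpha(X)\beta(X)\,\omega_H\big(\overline{X(F)}\big)$, the closure being taken in $X(\bA)$ \cite{pe1,bt1}.

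\sub{Linear quotients.}
We need slightly less than a GIT presentation.

\begin{definition}
A \emph{linear quotient} is a smooth projective $F$-variety $X$ of positive dimension with a $G$-torsor $U\to X$. Here $G$ is a connected reductive $F$-group, and $U$ is a $G$-stable open subset of a representation $V$, with complement of codimension at least two.
\end{definition}

\noindent
Since $U$ has trivial Picard group and only constant units, $\Pic X$ is the group of $F$-characters of $G$, and likewise over $\bar F$. The sections of the line bundle attached to $\chi$ are the polynomials $s$ on $V$ with $s(gu)=\chi(g)s(u)$. In particular, invariant polynomials are constant. The anticanonical class is the character $\kappa=\det V$. It is big, by Lemmas~\ref{index} and~\ref{cone} below.

\sub{New results.}
Our first theorem contains \eqref{manin}, as the case $\phi=1$.

\begin{maintheorem}\label{main}
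Let $X$ be a linear quotient over a number field $F$. There is a thin set $Z\subset X(F)$ such that, for every adelic metric on $K_X$ and every continuous function $\phi$ on $X(\bA)$,
\[
\lim_{B\to\infty}\ \frac1{B(\log B)^{r-1}}\sum_{\substack{x\in X(F)\setminus Z\\ H(x)\le B}}\phi(x)\ =\ \alpha(X)\,\beta(X)\int_{\overline{X(F)}}\phi\ d\omega_H .
\]
\end{maintheorem}

\begin{remark}\label{examples}{\ }
\begin{enumerate}
\item Adding a proper closed subvariety to $Z$ does not change the limit, because its adelic points form a closed set of measure zero.
\item The theorem applies to the moduli of stable representations of an acyclic quiver, whenever semistability implies stability and the unstable locus has codimension at least two.
\item It applies to the moduli of $m$ ordered points in $\bP^{k-1}$, for $k\ge2$ and $m\ge k+2$ prime to $k$, and to its twists by \'etale algebras of degree $m$.
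\item For $m\ge2$, it applies to the blow-up of $\bP^m$ at $m+2$ rational points in general position. This is the moduli space of $m+3$ points of $\bP^1$ with weights $(m-1,1,\dots,1)$. For $m=3$ it is a small resolution of the Segre cubic.
\end{enumerate}
\end{remark}

Theorem~\ref{main} will follow from a statement upstairs. Define $\deg:G(\bA)\to\fra$ by $\chi(\deg g)=\log|\chi(g)|$, and let $G(\bA)^b$ be the fiber over $b$. One can think of $G(F)\backslash G(\bA)^b$ as the space of framed arithmetic $G$-bundles of degree $b$. The Tamagawa measure of $G$ disintegrates as $dg=d_bg\,db$, and each of these spaces has volume $\tau(G)$, the Tamagawa number. Let $du$ be the Haar measure on $V(\bA)$ for which $V(F)$ has covolume one. By the codimension hypothesis, $U(\bA)$ has full measure in $V(\bA)$. We give $U(\bA)$ its own adelic topology, and extend functions on it by zero.

\begin{maintheorem}\label{gauged}
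There is a $G(F)$-stable subset $U^\circ\subset U(F)$, whose complement has thin image in $X(F)$, with the following property. For $\Phi\in C_c(U(\bA))$ and $b\in\fra$, put
\[
\mu_b(\Phi)=e^{-\kappa(b)}\int_{G(F)\backslash G(\bA)^b}\ \sum_{u\in U^\circ}\Phi(g^{-1}u)\ d_bg .
\]
\begin{enumerate}
\item The function $b\mapsto\mu_b(\Phi)$ is bounded, and is supported within a bounded distance of $\Lambda$.
\item For $b\in\Lambda$ outside a fixed finite union of hyperplanes, $\mu_{tb}(\Phi)\to\tau(G)\int\Phi\,du$ as $t\to+\infty$.
\end{enumerate}
\end{maintheorem}

\noindent
The set $U^\circ$ is given in Definition~\ref{trapped}. Working it out in one case gives the following.

\begin{maintheorem}\label{dp}
Let $X$ be any smooth del Pezzo surface of degree five over a number field, with the height $H$ of any adelic metric on $K_X$. The number of rational points of height at most $B$ that lie on none of the ten lines of $X_{\bar F}$ is asymptotic to $\alpha(X)\,\omega_H(X(\bA))\,B(\log B)^{r-1}$.
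\end{maintheorem}

\sub{Contents of the paper.}
Section~\ref{coweights} is geometric. It defines the index, finds its zeros, and proves the inequality that drives the count. Section~\ref{proofs} recalls what we need about adelic groups and proves the three theorems.

\section{The index of a coweight}\label{coweights}

\sub{Notation.}
Until \S\ref{rational} we work over $\bar F$. Fix a maximal torus $T$ and a Borel subgroup containing it. Let $\frt$ be the space of real coweights and $\frt^+$ the dominant cone, and choose a rational Weyl-invariant inner product on $\frt$. Restriction to the characters $\hat G$ of $G$ gives a map $p:\frt\to\bar\fra:=\Hom(\hat G,\bR)$. Let $\bar\Lambda\subset\bar\fra$ be dual to the effective cone of $X_{\bar F}$.

A coweight $\lambda\in\frt^+$ splits $V=V_-\oplus V_0\oplus V_+$ and $\frg=\frg_-\oplus\frg_0\oplus\frg_+$ by the signs of the weights. Notation such as $V_{\le c}$ has the evident meaning. Let $P=LN$ be the parabolic with Levi factor $L$ and unipotent radical $N$, whose Lie algebras are $\frg_0$ and $\frg_+$. It preserves $W_\lambda:=V_0\oplus V_+$, and we get a proper map
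\[
\eta_\lambda:G\times_PW_\lambda\longrightarrow V .
\]
The roots and the weights of $V$ cut $\frt^+$ into finitely many relatively open rational cones, the \emph{cells}. The data above are constant on each cell, and $W_\lambda$ can only grow on its boundary.

\begin{definition}
The \emph{index} of $\lambda\in\frt^+$ is $\delta(\lambda)=2\rho(\lambda)+\Tr(\lambda|V_-)$, where $2\rho(\lambda)=\Tr(\lambda|\frg_+)$. We call $\lambda$ \emph{covering} if $\eta_\lambda$ is onto. We call it \emph{principal} if $\eta_\lambda$ is birational and $\delta(\lambda)=0$.
\end{definition}

\noindent
The index is continuous, and linear on each cell. It can be rewritten as
\begin{equation}\label{mix}
\delta(\lambda)=\kappa(\lambda)-\big(\Tr(\lambda|V_+)-2\rho(\lambda)\big).
\end{equation}
In \S\ref{proofs}, $\kappa(\lambda)$ will be the logarithm of a height, and the bracket the logarithm of a number of lattice points times a volume.

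\begin{lemma}\label{index}
Let $\lambda$ be covering.
\begin{enumerate}
\item We have $\delta(\lambda)\ge0$. If equality holds, $\eta_\lambda$ is generically finite.
\item If $\lambda\ne0$, then $\kappa(\lambda)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By generic smoothness, $\frg w+W_\lambda=V$ for some $w\in W_\lambda$. The map $\xi\mapsto\xi w$ does not lower weights. For every $c>0$ it therefore induces a surjection $\frg/\frg_{>-c}\to V/V_{>-c}$. Hence
\[
\delta(\lambda)=\int_0^\infty\big(\dim\frg_{\le-c}-\dim V_{\le-c}\big)\,dc
\]
has a non-negative integrand. If the integral vanishes, small values of $c$ give $\dim\frg_-=\dim V_-$. The source and target of $\eta_\lambda$ then have the same dimension.

(ii) Choose $w\in W_\lambda\cap U$. Now $\xi\mapsto\xi w$ is injective, so $\dim V_{\ge c}\ge\dim\frg_{\ge c}$ for all $c>0$. Suppose that $\dim V_+=\dim\frg_+$. The orbit $Nw$ is then open in $w+V_+$, and it is closed because $N$ is unipotent. So it contains the component $w_0\in V_0$ of $w$. But $w_0$ is fixed by a non-trivial torus, and cannot lie in $U$. Thus $\dim V_+>\dim\frg_+$, and integration over $c$ gives $\Tr(\lambda|V_+)>2\rho(\lambda)$. Conclude by \eqref{mix} and (i).
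\end{proof}

\sub{Filtrations.}\label{filt}
A \emph{filtration} of $u\in V$ is a cocharacter $f$ of $G$ for which $\lim_{t\to0}f(t)u$ exists, taken up to conjugation by its parabolic. Its \emph{type} is its dominant conjugate. For integral $\lambda$, the filtrations of type $\lambda$ are the points of $\eta_\lambda^{-1}(u)$. Any two parabolics share a maximal torus. Two filtrations of $u$ can therefore be represented in one torus, and the sum of the representatives is again a filtration of $u$.

Call $u$ \emph{general} if it lies in the image of no $\eta_\lambda$ with $\lambda$ non-covering. This is a dense open $G$-stable condition. The types of the filtrations of a general vector are exactly the integral covering coweights.

\begin{lemma}\label{cone}
The image under $p$ of the set of covering coweights is $\bar\Lambda$.
\end{lemma}

\begin{proof}
The image is a finite union of closed rational polyhedral cones. It is convex, because filtrations of a general vector can be added. The Hilbert--Mumford criterion \cite[Prop.~2.5]{ki} says that some semi-invariant of weight a positive multiple of $\chi$ is non-zero at $u$ if and only if $\chi\ge0$ on all filtrations of $u$. Applied to general vectors, it shows that the dual of the image is the effective cone.
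\end{proof}

\begin{lemma}\label{birat}
Let $\lambda$ be principal. There is a dense open $L$-stable subset $V_0'\subset V_0$ such that $\eta_\lambda$ maps $G\times_P(V_0'\times V_+)$ isomorphically onto an open set $V'\subset V$. The complement of $V'$ has codimension at least two, and no other point maps to $V'$.
\end{lemma}

\begin{proof}
The map $\eta_\lambda$ is proper and birational, between smooth varieties. By Zariski's main theorem, it is an isomorphism over an open set $V'$ with complement of codimension at least two, whose preimage is exactly the \'etale locus. At $[1,w]$, the map is \'etale if and only if
\[
J(w):=\det\big(\frg_-\to V/W_\lambda,\ \xi\mapsto\xi w\big)\neq0 .
\]
The polynomial $J$ is semi-invariant under $L$, and its weight takes the value $\delta(\lambda)=0$ on $\lambda$. So it involves only the coordinates on $V_0$. Take $V_0'=\{J\ne0\}$.
\end{proof}

\begin{proposition}\label{unique}
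The map $p$ is injective on principal coweights. Every rational point of $\bar\Lambda$ is the image of a rational principal coweight.
\end{proposition}

\begin{proof}
\emph{Uniqueness.} Let $\lambda$ be principal, and let $\lambda'$ be covering with $p(\lambda')=p(\lambda)$. Let $\psi$ be a dominant character of the parabolic $P$ of $\lambda$, and $R$ the irreducible representation of highest weight $\psi$. Lemma~\ref{birat} gives an equivariant map $V'\to G/P\to\bP(R)$. As $\Pic V'=0$, it lifts to a nowhere vanishing map $V'\to R$, which extends to a polynomial map on $V$. The lift is unique up to a scalar. It is therefore an equivariant map
\[
\gamma:V\to R\otimes\chi^{-1}
\]
for some character $\chi$ of $G$. At a point of $V_0'$, its value is a highest weight vector of $\lambda$-weight zero, so $\psi(\lambda)=\chi(\lambda)$. The space $W_{\lambda'}$ meets $V'$, and $\gamma$ sends it to vectors of non-negative $\lambda'$-weights. Hence
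\[
\psi(\lambda')\ \ge\ \chi(\lambda')=\chi(\lambda)=\psi(\lambda).
\]
The linear form $(\lambda,\cdot)$ is a non-negative combination of such characters $\psi$, so $(\lambda,\lambda')\ge\|\lambda\|^2$. If $\lambda'$ is also principal, we add the symmetric inequality and obtain $\|\lambda-\lambda'\|^2\le0$.

\emph{Existence.} Let $b\in\bar\Lambda$ be rational. By Lemma~\ref{cone}, the covering coweights over $b$ form a non-empty finite union of rational polyhedra. Let $\lambda$ be one of least norm. It is rational, and after scaling $b$ we may take it integral.

Suppose that $\delta(\lambda)>0$, and scale further so that $\delta(\lambda)>\dim G$. Consider the stack of pairs $(\cE,s)$, where $\cE$ is a $G$-bundle on $\bP^1$ and $s$ is a section of the associated bundle $V_\cE$. By deformation theory, its dimension at any point is at least
\[
(h^0-h^1)(V_\cE)-(h^0-h^1)(\frg_\cE).
\]
Take for $\cE$ the bundle defined by $\lambda$, for which a weight $\chi$ gives a summand $\cO(\chi(\lambda))$. The pairs with this underlying bundle form a substack of dimension $h^0(V_\cE)-h^0(\frg_\cE)$. That is smaller than the bound, since
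\[
h^1(\frg_\cE)-h^1(V_\cE)\ \ge\ \delta(\lambda)-\dim G\ >\ 0 .
\]
So every pair $(\cE,s)$ is a limit of pairs $(\cE',s')$ with $\cE'$ of some type $\lambda'\ne\lambda$. By semicontinuity of the type \cite{ra}, $\lambda'$ lies in the convex hull of the Weyl orbit of $\lambda$. Thus $p(\lambda')=b$ and $\|\lambda'\|<\|\lambda\|$. The values of the sections $s$ at a given point of $\bP^1$ fill $W_\lambda$, so we may choose $s$ with a general value there. Nearby sections $s'$ also have a general value, and that value lies in $GW_{\lambda'}$. So $\lambda'$ is covering, contrary to minimality. We conclude that $\delta(\lambda)=0$.

Finally, suppose that a general vector has two distinct filtrations of type $\lambda$. Represent them in one torus. Their average is conjugate to a covering coweight over $b$ of smaller norm, which is impossible. So $\eta_\lambda$ is generically bijective, hence birational.
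\end{proof}

\sub{Rational coweights.}\label{rational}
We return to $F$. Take $T$ defined over $F$ and containing a maximal split torus $S$. Take the Borel subgroup inside a minimal $F$-parabolic containing the centralizer of $S$. Let $\frs\subset\frt$ be the real coweights of $S$, and $\frs^+=\frs\cap\frt^+$, with the induced cells. For $\lambda\in\frs^+$, the map $\eta_\lambda$ is defined over $F$. We identify $\fra$ with the Galois invariants in $\bar\fra$. Then $p(\frs)=\fra$, and $\Lambda=\bar\Lambda\cap\fra$, as one sees by taking norms of semi-invariants.

On a covering cell, the non-negative linear function $\delta$ vanishes everywhere or nowhere. So being principal is a property of cells. A \emph{chamber} is a principal cell $\sigma\subset\frs^+$ of dimension $r$. The subtorus $A\subset S$ that it spans is central in $L$ and acts trivially on $V_0$. By Proposition~\ref{unique}, $p$ maps the span of $\sigma$ isomorphically onto $\fra$. Below, $\pi_1$ refers to complex points, for a fixed embedding $\bar F\subset\bC$.

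\begin{lemma}\label{slice}
Let $\sigma$ be a chamber.
\begin{enumerate}
\item The group $L$ has an open orbit $Y\subset V_0'$. The open set $\Omega_\sigma=G\times_P(Y\times V_+)$ of $V$ has complement of codimension at least two.
\item For $y\in Y(F)$, let $Q_y\subset P$ be the stabilizer of the affine space $E_y=y+V_+$, so that $\Omega_\sigma=G\times_{Q_y}E_y$. Then $Q_y$ is connected, and $\pi_1(Q_y)\to\pi_1(G)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $V_0'$ contains an $L$-stable divisor. Adding its conjugates, we may take it defined over $F$. By Lemma~\ref{birat} it induces a $G$-stable divisor in $V'$. The closure of that divisor is cut out by a non-constant semi-invariant, whose weight $\chi$ is an $F$-character. This semi-invariant is non-zero somewhere on $V_0'$, so $\chi$ is trivial on $A$. Then $\chi$ is trivial, which is impossible because invariants are constant.

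So there is no such divisor. In particular, $L$-invariant rational functions on $V_0$ are constant, and by Rosenlicht's theorem there is an open orbit. Its complement in $V_0'$ has codimension at least two, which proves (i).

By (i), $\Omega_\sigma(\bC)$ is $2$-connected. It fibers over $(G/Q_y)(\bC)$ in affine spaces. Part (ii) follows from the homotopy sequence of $Q_y\to G\to G/Q_y$.
\end{proof}

\begin{definition}\label{trapped}
A point of $U(F)$ is \emph{trapped} if it lies in one of the following sets, with $\lambda\in\frs^+$:
\begin{enumerate}[label=(\alph*)]
\item the image of $\eta_\lambda$, for $\lambda$ not covering;
\item the set $G(F)W_\lambda(F)$, for $\lambda$ covering, of index zero, and not principal;
\item the complement of $\Omega_\sigma$, for a chamber $\sigma$.
\end{enumerate}
The remaining points of $U(F)$ form the set $U^\circ$.
\end{definition}

\noindent
Finitely many sets occur. Those in (a) and (c) are proper closed $G$-stable subvarieties. In (b), $\eta_\lambda$ is generically finite of degree at least two, by Lemma~\ref{index}, and the same is true of its quotient $\eta_\lambda^{-1}(U)/G\to X$. So the trapped points are thin in $V$ and have thin image in $X$. By Hilbert irreducibility, $U^\circ$ is Zariski dense.

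\begin{remark}
Case (b) does occur. The variety $\mathrm{Hilb}^2\bP^2$ is a quotient of $(F^2)^{\oplus3}\oplus\mathrm{Sym}^2F^2$ by $\mathrm{GL}_2\times\bG_m$, with $\bG_m$ scaling the last summand. Take a coweight that is positive on the first summand and has weights $(a,0,-a)$ on the second, with $a>0$. It has index zero and degree two, and it traps the binary forms that split over $F$. This is the thin set found in \cite{lr}.
\end{remark}

\sub{The index inequality.}
Call $\lambda\in\frs^+$ \emph{admissible} if $W_\lambda(F)$ meets $U^\circ$. The admissible coweights form a union of closures of cells. They are covering, so $p$ maps them into $\Lambda$.

\begin{proposition}\label{ineq}
Over each $b\in\Lambda$ there is a unique principal coweight $\lambda_b\in\frs^+$. The map $b\mapsto\lambda_b$ is Lipschitz, and $\lambda_b$ lies in a chamber when $b$ avoids a certain finite union of hyperplanes. There is a constant $c>0$ such that
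\[
\delta(\lambda)\ \ge\ c\,\|\lambda-\lambda_{p(\lambda)}\|\qquad\text{for all admissible }\lambda .
\]
\end{proposition}

\begin{proof}
An admissible coweight of index zero is principal, by Definition~\ref{trapped}.b. Conversely, let $\lambda\in\frs^+$ be principal. A point of $U^\circ\cap V'$ lifts to a rational point of $G\times_PW_\lambda$. Since $G(F)$ is transitive on $(G/P)(F)$, a translate of that point lies in $W_\lambda(F)$, and $\lambda$ is admissible. So the principal coweights in $\frs^+$ are the admissible zeros of $\delta$. They form a finite union of closed polyhedral cones, whose image in $\Lambda$ is closed.

We check that this image contains each rational $b\in\Lambda$. After scaling, there is an integral principal $\lambda\in\frt^+$ over $b$. A vector $u\in V(F)$ that lies in $V'$ has a unique filtration of type $\lambda$. Its Galois conjugates are filtrations of $u$ whose types are principal and lie over $b$. By Proposition~\ref{unique} they all have type $\lambda$, so they coincide. The filtration thus consists of an $F$-parabolic and an $F$-rational central cocharacter of its Levi quotient. It is then $G(F)$-conjugate to an element of $\frs^+$, which must be $\lambda$.

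So $\lambda_b$ exists for all $b\in\Lambda$. It is linear on each of finitely many closed cones that cover the convex set $\Lambda$, and is therefore Lipschitz. Principal cells other than chambers map into hyperplanes.

Let now $\lambda$ lie in the closure of an admissible cell, with generators $e_i$. Write $\lambda=\sum t_ie_i$ with $t_i\ge0$, and let $\lambda^0$ be the sum of the terms with $\delta(e_i)=0$. Then $\lambda^0$ is principal, so $\lambda^0=\lambda_{p(\lambda^0)}$. The other generators have positive index, so $\|\lambda-\lambda^0\|=O(\delta(\lambda))$. The Lipschitz property now gives the inequality.
\end{proof}

\noindent
We extend $b\mapsto\lambda_b$ to a Lipschitz map on all of $\fra$, by first projecting to the nearest point of $\Lambda$.

\section{Proofs of Theorems 1, 2 and 3}\label{proofs}

\sub{Outline.}
Reduction theory attaches a dominant coweight $\lambda$ to each arithmetic bundle. The bundles of type near $\lambda$ contribute $O(e^{-\delta(\lambda)})$ to $\mu_b$. Once the trapped points are gone, Proposition~\ref{ineq} leaves only the types near $\lambda_b$. For those bundles, the sections lie in finitely many of the affine spaces $E_y$, where they fill boxes that are long in every direction. Sums may then be replaced by integrals. The integrals add up to $\tau(G)\int\Phi$ in every chamber, because $Q_y$ and $G$ have the same fundamental group.

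\sub{Adelic ingredients.}\label{ingr}
For $\lambda\in\frs$, let $e^\lambda\in S(\bA)$ be trivial at the finite places, with $\chi(e^\lambda)=e^{\chi(\lambda)/n}$ at each infinite place for all characters $\chi$ of $S$. Then $\deg e^\lambda=p(\lambda)$. We use the following known results.

\begin{enumerate}[label=(\alph*)]
\item \emph{Reduction theory} \cite{bo}. There is a compact set $\cC\subset G(\bA)^0$ such that, for all $b$ and all measurable $\Psi\ge0$ on $G(F)\backslash G(\bA)^b$,
\[
\int\Psi\,d_bg\ \ll\ \int_{\lambda\in\frs^+,\ p(\lambda)=b}e^{-2\rho(\lambda)}\sup_{k\in\cC}\Psi(e^\lambda k)\,d\lambda .
\]
The implied constant depends only on $G$. This is integration over a Siegel set in Iwasawa coordinates.

\item \emph{Local cohomology} (Kneser, Kottwitz; see \cite[\S5]{bor}). At a finite place $v$, the set $H^1(F_v,G)$ is in bijection with the torsion subgroup of the local Galois coinvariants of the algebraic fundamental group of $G$.

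\item \emph{Global cohomology} \cite[Thms.~5.4 and 5.11]{bor}. Let $Q$ be a connected linear $F$-group with $\pi_1(Q)$ torsion-free, and let $D$ be its largest torus quotient. Then $H^1(F_v,Q)=H^1(F_v,D)$ at finite places. Moreover, $H^1(F,Q)$ is the fiber product of $H^1(F,D)$ and $\prod_{v|\infty}H^1(F_v,Q)$ over $\prod_{v|\infty}H^1(F_v,D)$. (The unipotent radical does not affect these sets.)

\item \emph{Tamagawa numbers} \cite{ono1,san,ko}. For $Q$ as in (c),
\[
\tau(Q)=\tau(D)=\#H^1(F,\hat D)\,/\,\#\Sha(D),
\]
where $\Sha(D)$ is the finite group of locally trivial classes in $H^1(F,D)$. If $Q$ is not unimodular we use its right-invariant measure, for which $\tau(Q)$ is the Tamagawa number of the reductive quotient.

\item \emph{Thin sets} \cite[\S3.6]{se}. Given a thin subset of $F^m$, there are a constant $\theta<1$ and infinitely many primes $\frp$ for which its $\frp$-integral points occupy at most $\theta\,\Nm\frp^m$ residue classes modulo $\frp$.
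\end{enumerate}

\begin{lemma}\label{galois}
Let $D$ be the largest torus quotient of $G$.
\begin{enumerate}
\item The set $H^1(F_v,G)$ is trivial for almost all $v$, the group $\pi_1(G)$ is torsion-free, and $H^1(F,G)$ is finite.
\item For $Q=Q_y$ as in Lemma~\ref{slice}, the largest torus quotient of $Q$ is $D$, and $\tau(Q)=\tau(G)$. Each $G(\bA)$-orbit in $(G/Q)(\bA)$ contains exactly one $G(F)$-orbit of rational points.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Any twist of $U$ is open in a vector space, and so has points. Hence the map $X(F_v)\to H^1(F_v,G)$ that classifies the fibers of the torsor is onto. For almost all $v$ it is also trivial, by Lang's theorem, because $X(F_v)=X(\cO_v)$. Applying (b) at such a place where $G$ splits shows that $\pi_1(G)$ has no torsion. The local cohomology sets are finite, and by (c) the localization map on $H^1(F,G)$ has finite fibers. So $H^1(F,G)$ is finite.

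(ii) Since $\pi_1(Q)=\pi_1(G)$, the map of torus quotients is an isomorphism, and (d) applies. Over any field, the orbits of $G$ on the points of $G/Q$ are classified by the kernel of $H^1(Q)\to H^1(G)$. By (c), this kernel is trivial at finite places, and the global kernel is the product of the kernels at the infinite places. Lang's theorem gives transitivity on integral points at almost all places, so this product also classifies the adelic orbits.
\end{proof}

\sub{Unfolding.}\label{unfold}
Fix $\Phi\in C_c(U(\bA))$, which we may assume non-negative, and a chamber $\sigma$. Let $y$ run over representatives of $L(F)\backslash Y(F)$. These also represent the $G(F)$-orbits of rational points of $G\times_PY$. Since $U^\circ\subset\Omega_\sigma(F)$, we have
\begin{equation}\label{unfolded}
\mu_b(\Phi)=\sum_y\int_{Q_y(F)\backslash G(\bA)^b}\Theta_y\,d_bg,\qquad
\Theta_y(g)=|\kappa(g)|^{-1}\sum_{w\in E_y(F)\cap U^\circ}\Phi(g^{-1}w).
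\end{equation}
We compare $\Theta_y$ with
\[
I_y(g)=|\kappa(g)|^{-1}\int_{E_y(\bA)}\Phi(g^{-1}w)\,dw ,
\]
where $dw$ is the Tamagawa measure. For $b\in p(\sigma)$ and a compact set $\cK\subset G(\bA)^0$, let $\cK_b$ be the image of $N(\bA)e^{\lambda_b}\cK$ in $Q_y(F)\backslash G(\bA)^b$.

\begin{theorem}\label{tech}{\ }
\begin{enumerate}
\item There are constants $c,C>0$ with the following properties. If $b$ is at distance more than $C$ from $\Lambda$, then $\mu_b(\Phi)=0$. For all $b\in\fra$ and $R\ge0$, the points $g$ outside
\[
G(F)\cdot\{e^\lambda:\|\lambda-\lambda_b\|<R\}\cdot\cC
\]
contribute at most $Ce^{-cR}$ to $\mu_b(\Phi)$.
\item Let $\lambda\to\infty$ along a ray in $\sigma$. For every $\Psi\in C_c\big((E_y\cap U)(\bA)\big)$,
\[
e^{-\Tr(\lambda|V_+)}\sum_{w\in E_y(F)\cap U^\circ}\Psi(e^{-\lambda}w)\ \longrightarrow\ \int\Psi\,dw .
\]
\item The volume of $\cK_b$ is $O(e^{-2\rho(\lambda_b)})$, and $\int_{\cK_b}I_y\,d_bg$ is independent of $b\in p(\sigma)$. Moreover,
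\[
\sum_y\int_{Q_y(F)\backslash G(\bA)^b}I_y\,d_bg=\tau(G)\int\Phi\,du .
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \ref{tech}.i]
Let $g=e^\lambda k$, with $\lambda\in\frs^+$, $p(\lambda)=b$ and $k\in\cC$. If $\Phi(g^{-1}u)\ne0$, then $e^{-\lambda}u$ lies in a fixed compact subset of $V(\bA)$. The component $u_\chi$ of $u\in V(F)$ in a weight space of $S$ then lies in a fixed lattice, and has length $O(e^{\chi(\lambda)/n})$. So there are $O(e^{\Tr(\lambda|V_+)})$ such vectors $u$. Furthermore, $u_\chi=0$ whenever $\chi(\lambda)<-C_1$, for a suitable constant $C_1$.

Suppose that one of these vectors lies in $U^\circ$. The polyhedral cone
\[
\{\lambda'\in\frs^+ : \chi(\lambda')\ge0\text{ whenever }u_\chi\ne0\}
\]
consists of admissible coweights. Finitely many such cones occur, and $\lambda$ violates the defining inequalities by at most $C_1$. So $\lambda$ is within a bounded distance of an admissible coweight, and $b$ is within a bounded distance of $\Lambda$. Proposition~\ref{ineq} now gives $\delta(\lambda)\ge c\|\lambda-\lambda_b\|-O(1)$.

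By (\ref{ingr}.a) and \eqref{mix}, the contribution in question is at most a constant times the integral of
\[
e^{-\kappa(\lambda)-2\rho(\lambda)+\Tr(\lambda|V_+)}=e^{-\delta(\lambda)}\ \ll\ e^{-c\|\lambda-\lambda_b\|}
\]
over those $\lambda$ as above for which $\|\lambda-\lambda_b\|\ge R$. The claim follows, with a smaller $c$.
\end{proof}

\begin{proof}[Proof of \ref{tech}.ii]
Choose coordinates $x_1,\dots,x_m$ on $E_y$ from a basis of $S$-weight vectors of $V_+$, with weights $\chi_i$. Put $q_i=e^{\chi_i(\lambda)}$ and $q=\min q_i$. Along the ray, $q\to\infty$ and $q_i\le q^{O(1)}$. Since $\Omega_\sigma=G\times_{Q_y}E_y$, the closed set $M=E_y\setminus U$ has codimension at least two in $E_y$.

By uniform approximation, we may take $\Psi$ to be a product of local functions, locally constant at the finite places. At almost all $\frp$, the factor is the indicator function of the integral points that do not reduce into $M$. After rescaling the coordinates, the points to be counted lie in a box
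\[
\{x\in\cO^m : \|x_i\|\ll q_i^{1/n}\},
\]
which has $\asymp\prod q_i=e^{\Tr(\lambda|V_+)}$ elements. Drop the condition $w\in U^\circ$, and drop the condition on reduction at the primes of norm greater than some large $z$. What remains is a Riemann sum, which converges to the corresponding integral. As $z\to\infty$, that integral tends to $\int\Psi$. We must bound the proportion of the box affected by the two changes.

\emph{Trapped points.} These are thin in $E_y$. Indeed, no proper closed $G$-stable subvariety contains $E_y$. For a map $\eta$ as in (\ref{trapped}.b), the product $G\times\eta^{-1}(E_y)$ is a $Q_y$-torsor over $\eta^{-1}(\Omega_\sigma)$. As $Q_y$ is connected, $\eta^{-1}(E_y)$ is geometrically integral, and it has the same degree over $E_y$ as $\eta$. Now apply (\ref{ingr}.e) at $j$ primes. The limiting proportion of trapped points is at most $\theta^j$ for every $j$, so it is zero.

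\emph{Large primes.} A residue class modulo $\frp$ contains a proportion $O(\Nm\frp^{-1}+q^{-1})$ of the values of each $x_i$, and $M$ has $O(\Nm\frp^{m-2})$ points modulo $\frp$. So the primes with $z<\Nm\frp\le q$ affect a proportion $O(1/z)$.

We claim that, for any closed $M$ of codimension at least two, the primes with $\Nm\frp>q$ affect a proportion $o(1)$. We use induction on $m$; for $m\le1$ the set $M$ is empty. Take $M$ irreducible, and project it to the coordinates $x'=(x_1,\dots,x_{m-1})$. If the closure of the image has codimension at least two, the inductive hypothesis applies. Otherwise $M$ is generically finite over an irreducible hypersurface $f(x')=0$. It then satisfies a polynomial equation in $x_m$ whose leading coefficient $f_1(x')$ is prime to $f$. We discard the points with $f(x')=0$, a proportion $O(1/q)$. By induction, we also discard those where a prime of norm greater than $q$ divides both $f(x')$ and $f_1(x')$. For each remaining $x'$, the number $f(x')$ has norm $q^{O(1)}$, and so has $O(1)$ prime factors of norm greater than $q$. Each of these allows $O(1)$ residue classes for $x_m$, which is a proportion $O(1/q)$. This proves the claim.

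Letting $\lambda\to\infty$ and then $z\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of \ref{tech}.iii]
The group $Q_y$ is the semidirect product of $N$ with the stabilizer of $y$ in $L$. The function $I_y$ is left invariant under $Q_y(F)N(\bA)$. For $\lambda$ in the span of $\sigma$, the element $e^\lambda$ normalizes that group. Left translation by $e^\lambda$ multiplies the measure on $Q_y(F)N(\bA)\backslash G(\bA)$ by $e^{-\Tr(\lambda|\frg_+)}$, and multiplies $I_y$ by $e^{\Tr(\lambda|V_+)-\kappa(\lambda)}$. Here $\frg_+$ and $V_+$ are those of $\sigma$. The two factors cancel, by \eqref{mix}, because $\delta$ vanishes on $\sigma$. This proves the first two claims. It also shows that the full integral of $I_y$ in degree $b$ is independent of $b\in\fra$.

To evaluate that integral, consider the map $G\times E_y\to\Omega_\sigma$, $(g,w)\mapsto g^{-1}w$. It is a torsor for the diagonal left action of $Q_y$. The volume form $du$ on the base, together with a right-invariant volume form on $Q_y$, defines a nowhere vanishing volume form on $G\times E_y$. The units on this variety are constant multiples of characters of $G$. The behavior under right translations of $G$ then shows that the form is a constant multiple of $\kappa(g)^{-1}dg\,dw$.

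Pass to adelic measures. The constant disappears by the product formula. The convergence factors for $G$ and $Q_y$ agree, since the two groups have the same characters. Hence, for $\varphi\in C_c(\fra)$,
\[
\int_{Q_y(F)\backslash G(\bA)}\varphi(\deg g)\,I_y(g)\,dg=\tau(Q_y)\int_\fra\varphi\,db\ \int_{G(\bA)E_y(\bA)}\Phi\,du .
\]
By Lemma~\ref{galois}.ii, $\tau(Q_y)=\tau(G)$, and the sets $G(\bA)E_y(\bA)$ partition $\Omega_\sigma(\bA)$. The latter has full measure in $V(\bA)$, by Lemma~\ref{slice}.i. Summing over $y$ gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gauged}]
Part (i) is Theorem~\ref{tech}.i with $R=0$. For (ii), Proposition~\ref{ineq} lets us assume that $b\to\infty$ along a ray in $p(\sigma)$, for a chamber $\sigma$.

Fix $y$ and $\cK$. The quotient $N(F)\backslash N(\bA)$ is compact, and conjugation by $e^{-\lambda_b}$ keeps compact subsets of $N(\bA)$ bounded. So each point of $\cK_b$ has a representative $e^{\lambda_b}k$, with $k$ in a compact subset of $G(\bA)^0$ independent of $b$. The functions $w\mapsto\Phi(k^{-1}w)$ have a common compact support and form a compact family for the uniform norm. Theorem~\ref{tech}.ii therefore holds uniformly for them. Since $\delta(\lambda_b)=0$, this says that $\Theta_y-I_y=o(e^{2\rho(\lambda_b)})$ on $\cK_b$. By Theorem~\ref{tech}.iii,
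\begin{equation}\label{compare}
\int_{\cK_b}\Theta_y\,d_bg=\int_{\cK_b}I_y\,d_bg+o(1),
\end{equation}
and the integral on the right does not depend on $b$. Sum over finitely many $y$, then let $\cK$ and the set of $y$ grow. From \eqref{unfolded} we get $\liminf\mu_b(\Phi)\ge\tau(G)\int\Phi$.

For the upper bound, fix $R$. Up to an error $Ce^{-cR}$, the integral $\mu_b(\Phi)$ comes from the $G(F)$-orbits of pairs $(g,u)$, with $u\in U^\circ$, for which $e^{-\lambda_b}g$ and $e^{-\lambda_b}u$ lie in compact sets independent of $b$. Far enough along the ray, this forces $u\in W_{\lambda_b}(F)$. It also confines the component $u_0\in V_0(F)$ to a finite set independent of $b$. Since $u\in\Omega_\sigma$, Lemma~\ref{birat} shows that $u_0\in Y(F)$. For each such $u_0$, choose an element of $L(F)$ that moves it to its representative $y$. This element commutes with $e^{\lambda_b}$. So all these pairs are accounted for in \eqref{unfolded} by finitely many $y$ and by the regions $\cK_b$ of a single compact set $\cK$. Now \eqref{compare} gives
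\[
\limsup\mu_b(\Phi)\le\tau(G)\int\Phi\,du+Ce^{-cR},
\]
and we let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first count the image of $U^\circ$ in $X(F)$. The quotient of volume forms $du/dg$ trivializes the pull-back of $K_X$ to $U$. The product of its local norms is a positive continuous function $h$ on $U(\bA)$. It satisfies $h(gu)=|\kappa(g)|\,h(u)$, and on $U(F)$ it is the pull-back of the height.

The image $X_1$ of $U(\bA)$ is open and closed in $X(\bA)$, and $U(\bA)\to X_1$ is a principal $G(\bA)$-bundle. The quotient of the invariant measure $h^{-1}du$ by $dg$ is $\omega_H$. Locally this is the definition of $\omega_v$. Globally, the normalizing factors of $dg$ are inverse to those of $\omega_H$, because $\hat G=\Pic X_{\bar F}$.

We may assume $\phi\ge0$. Choose $\Phi\ge0$ in $C_c(U(\bA))$ whose integral along the fibers is $\phi|_{X_1}$. Unfolding, the sum of $\phi$ over the points of $G(F)\backslash U^\circ$ of height at most $B$ equals
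\[
\int_\fra e^{\kappa(b)}\,\mu_b\big(\Phi\cdot\mathbf 1_{h\le Be^{-\kappa(b)}}\big)\,db .
\]
By Lemmas~\ref{index}.ii and~\ref{cone}, $\kappa$ is positive on $\Lambda\setminus\{0\}$. By Theorem~\ref{gauged}.i, the range $\kappa(b)\le1$ therefore contributes $O(1)$. In the remaining range, write $b=(\log B+t)\,b_1$ with $\kappa(b_1)=1$. After division by $B(\log B)^{r-1}$, the integral becomes
\[
\iint_{t>1-\log B}e^t\Big(1+\frac t{\log B}\Big)^{r-1}\mu_{(\log B+t)b_1}\big(\Phi\cdot\mathbf 1_{h\le e^{-t}}\big)\,dt\,db_1 .
\]
On the support, $b_1$ is bounded, $t$ is bounded above, and the integrand is $O(e^t)$. For all but countably many $t$, the level set $h=e^{-t}$ has measure zero, so Theorem~\ref{gauged}.ii extends to the truncated function. For $b_1\notin\Lambda$, the integrand eventually vanishes. The slice $\Lambda\cap\{\kappa=1\}$ has volume $\alpha(X)$. By dominated convergence, the limit is
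\begin{equation}\label{onetwist}
\alpha(X)\,\tau(G)\int\Phi\,h^{-1}du=\alpha(X)\,\tau(D)\int_{X_1}\phi\,d\omega_H .
\end{equation}

The set $X(F)$ is the disjoint union of the images of the twists $U_\xi(F)$, over the finite set of classes $\xi\in H^1(F,G)$. Each $U_\xi\subset V_\xi$ presents $X$ as a linear quotient by an inner form $G_\xi$, with the same torus quotient $D$. Let $Z$ be the union of the images of the trapped sets of all the twists; it is thin. Formula \eqref{onetwist} holds for each twist, with the image $X_\xi$ of $U_\xi(\bA)$ in place of $X_1$.

Two sets $X_\xi$ coincide if the classes agree at every place, and are disjoint otherwise. By (\ref{ingr}.c), each occurs $\#\Sha(D)$ times. By (\ref{ingr}.d),
\[
\tau(D)\cdot\#\Sha(D)=\#H^1(F,\hat D)=\beta(X).
\]
Finally, the union of the $X_\xi$ is closed and contains $X(F)$. Rational points are dense in it, by weak approximation on the $U_\xi$. So it equals $\overline{X(F)}$, and summing \eqref{onetwist} over $\xi$ proves the theorem.
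\end{proof}

\begin{proof}[Proof of Theorem~\ref{dp}]
Over $\bar F$, the surface is $(\bP^1)^5/\!/\mathrm{PGL}_2$. Its lines are the loci where two points collide, and its automorphism group is the symmetric group $S_5$. Its $F$-forms are therefore the twists by \'etale $F$-algebras $K$ of degree five \cite[\S3.1]{sk}. So $X=U/G$, with
\[
V=F^2\otimes_FK,\qquad G=(\mathrm{GL}_2\times\mathrm{Res}_{K/F}\bG_m)/\{(t,t^{-1})\}.
\]
Geometrically, $U$ consists of five non-zero vectors in the plane, no three of them proportional. Its complement has codimension two, and $G$ acts freely on it.

The character $\det^3\cdot\Nm_{K/F}$ sends $(t,t^{-1})$ to $t$, so $G$ is a direct factor of $\mathrm{GL}_2\times\mathrm{Res}_{K/F}\bG_m$. Hence $H^1(\cdot,G)$ is trivial over $F$ and its completions, and $\hat G$ is a summand of a permutation module. This gives $\overline{X(F)}=X(\bA)$ and $\beta(X)=1$.

It remains to find the trapped points. If $W_\lambda$ forces one of the five vectors to vanish, it misses $U$. Otherwise, either $P=G$ and $\eta_\lambda$ is the identity, or $G/P=\bP^1$ and $W_\lambda$ confines some number $j$ of the vectors to the first axis. For $j\ge2$, the image in $X$ lies on the lines. For $j=1$, the map $\eta_\lambda$ is birational. For $j=0$, it is onto and not generically finite. So the sets in (\ref{trapped}.a) map into the lines, and (\ref{trapped}.b) does not occur. The sets in (\ref{trapped}.c) have codimension at least two, and give finitely many points of the surface. The result now follows from Theorem~\ref{main} and Remark~\ref{examples}.i.
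\end{proof}

\end{document}
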